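\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\A{\mathcal A}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\T{\mathbb T}
\def\e{\epsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Cocycles of diffeomorphisms]
{Failure of periodic approximation for cocycles of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lyapunov exponents of a H\"older matrix cocycle with respect to a hyperbolic measure
are limits of its exponents at periodic orbits. We show that this fails for cocycles of
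smooth volume preserving diffeomorphisms, even over a Bernoulli shift. We construct a
Lipschitz cocycle with a positive exponent whose return maps at all periodic points have
finite order. On every closed manifold of dimension at least $11$ we also construct a free
group of volume preserving diffeomorphisms in which each element has subexponential growth
of derivatives, and hence zero topological entropy, while each finitely supported generating
random walk has a positive exponent and positive entropy.
\end{abstract}

\maketitle

\section{Introduction and statements of the results}

Periodic orbits of a hyperbolic system control the growth of linear cocycles over it.
B.~Kalinin \cite{K} proved that the Lyapunov exponents of a H\"older matrix cocycle are
approximated by its exponents at periodic orbits, and deduced the Liv\v{s}ic theorem for
matrix cocycles. For an arbitrary hyperbolic measure the approximation is based on the
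closing lemma of A.~Katok \cite{Kt}. It is due to Z.~Wang and W.~Sun \cite{WS} for the
derivative cocycle and to B.~Kalinin and V.~Sadovskaya \cite{KS2} in general. Related results
are the Berger--Wang formula \cite{BW}, the law of large numbers for the spectral radius
\cite{AS}, and the approximation for cocycles with holonomies \cite{BLR}. For Banach
cocycles the norms of the periodic return maps still give the upper exponent, but their
spectral radii may not \cite{KS1,KS2}.

Rigidity problems lead to the same question for cocycles of diffeomorphisms of a compact
manifold. If all periodic return maps are the identity, then the exponents vanish and the
cocycle is a coboundary. This was shown in low dimensions by A.~Kocsard and R.~Potrie
\cite{KP} and in general by A.~Avila, A.~Kocsard, and X.-C.~Liu \cite{AKL}. Cocycles with
conjugate periodic data are studied in \cite{S}. For area preserving maps of a surface a
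positive exponent means hyperbolicity, so the closing lemma applies. This is the first step
in the solution of the Burnside problem for area preserving groups of bounded exponent on the
sphere \cite{HKR}. The vanishing of exponents is also a central step in the work on Zimmer's
conjecture \cite{BFH}. In higher dimensions a positive exponent may be accompanied by zero
ones, and the closing lemma is not available. We show that in this case the approximation
itself is false.

\begin{definition}
Let $f$ be a homeomorphism of a compact metric space $X$ and let $M$ be a closed manifold
with a smooth volume. A family $\A_x$, $x\in X$, of volume preserving $C^\infty$
diffeomorphisms of $M$ generates the {\em cocycle}
$\A^n_x=\A_{f^{n-1}x}\circ\dots\circ\A_x$. We call it {\em Lipschitz} if $\A_x$ and
$\A_x^{-1}$ are Lipschitz in $x$ in every $C^r$ distance. Its {\em exponent} with respect to
an $f$-invariant probability measure $\mu$ is
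$$
\la(\A,\mu)=\lim_{n\to\infty}\frac1n\int_X\int_M\log\|D_y\A^n_x\|\,dy\,d\mu(x).
$$
A diffeomorphism $g$ has {\em subexponential growth} if
$\,n^{-1}\log\max_y\|D_yg^n\|\to0$.
\end{definition}

Periodic approximation would imply that $\la(\A,\mu)=0$ whenever all return maps $\A^k_p$,
$p=f^kp$, have subexponential growth.

Over a measure whose support contains no periodic points, nonzero exponents are easy to hide
from the periodic data. Over a shift, take a function $\alpha$ that vanishes on this support
and whose sum along each periodic orbit lies in $\Q\setminus\Z$. For a flow $\psi$, set
$\A_x(\theta,y)=(\theta+\alpha(x),\psi^{\cos2\pi\theta}y)$, where $\theta\in\T=\R/\Z$. All
return maps have finite order, while over the support the cocycle has the growth of $\psi$.
This is the mechanism behind the failure of the Berger--Wang formula for Euclidean isometries
\cite{BF}. It depends on the triviality of $\alpha$ over the measure, so it says nothing
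about equilibrium states or random compositions. Our results concern these measures.

\begin{theorem}\label{main cocycle}
Let $f$ be the full shift on four symbols and let $\mu$ be its measure of maximal entropy.
There exist a closed manifold $M$ of dimension $8$ and a Lipschitz cocycle $\A$ of volume
preserving $C^\infty$ diffeomorphisms of $M$ such that
\begin{itemize}
\item[(i)] $\A^k_p$ has finite order for every periodic point $p=f^kp$;
\item[(ii)] $\la(\A,\mu)>0$.
\end{itemize}
\end{theorem}

Thus every return map preserves a smooth Riemannian metric, and yet the cocycle has a
positive exponent on a set of positive measure for the product of $\mu$ and the volume.

The next theorem gives a counterexample among group actions. A finitely supported probability
measure $\nu$ on a group of diffeomorphisms defines the locally constant cocycle $\A_x=x_0$
over the Bernoulli shift with measure $\nu^\Z$. We denote its exponent by $\la(\nu)$.

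\begin{theorem}\label{main group}
Let $M$ be a closed manifold of dimension at least $11$ with a smooth volume. There exist
volume preserving $C^\infty$ diffeomorphisms $a$ and $b$ of $M$, arbitrarily $C^\infty$ close
to the identity, which freely generate a group $F$ such that
\begin{itemize}
\item[(i)] every element of $F$ has subexponential growth;
\item[(ii)] $\la(\nu)>0$ for every finitely supported probability measure $\nu$ whose
support generates $F$ as a group.
\end{itemize}
\end{theorem}

By (i), every element of $F$ has zero topological entropy and zero exponents for all of its
invariant measures. By (ii) and the entropy formula for random diffeomorphisms \cite{LY},
random compositions have positive entropy with respect to the volume.

\begin{remark}
Since $a$ and $b$ are isotopic to the identity, the cocycle with values $a$ and $b$ extends to
a smooth cocycle over Smale's horseshoe map of the sphere, equal to the identity at the sink
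and at the source. So the approximation also fails over a smooth base with a hyperbolic
measure, which is the setting of \cite{KS2}.
\end{remark}

\begin{remark}
These theorems do not settle the Burnside problem for diffeomorphism groups. The cocycle in
Theorem \ref{main cocycle} is not locally constant, and the group in Theorem \ref{main group}
is free. We also do not know the least dimensions in which such examples exist.
\end{remark}

In both examples the exponent comes from a smooth $SL(2)$-valued cocycle over auxiliary maps
of zero entropy, which are built by the conjugation method of Anosov and Katok \cite{AK,FK}.
Positivity of the random exponent follows from an open condition. The main work is to destroy
the growth along a given periodic word by a $C^\infty$ small perturbation. As in the
Ma\~n\'e--Bochi theorem \cite{B}, we send an expanded direction to a direction that will be
contracted. Smooth perturbations of this kind were found by Y.~Wang and J.~You \cite{WY} for
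special quasiperiodic cocycles. Proposition \ref{cancel} produces such cancellations for any
cocycle that is trivial on suitable strips, and it does so along all orbits crossing these
strips at once.

\section{Preliminaries}

We denote by $G$ either $SL(2,\R)$ or $SL(2,\C)$ and by $\mathfrak g$ its Lie algebra. We set
$$
D(u)=\begin{pmatrix}e^u&0\\0&e^{-u}\end{pmatrix},\qquad
U^+(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
U^-(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
$$
For $s\in\T$ we write $|s|$ for the distance to $0$. The letters $C$ and $c$ denote positive
constants that may change from line to line.

\subsection{Products of matrices}
Let $A_0,\dots,A_{n-1}\in G$ have norms at most $C_0$. We define
\begin{equation}\label{S}
v_0=(1,0),\qquad v_{i+1}=A_iv_i,\qquad S=\sum_{0\le i\le j\le n}|v_i|^2/|v_j|^2 .
\end{equation}
The sum $S$ measures how far the lengths $|v_i|$ are from being increasing. The constants in
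the next two lemmas do not depend on $n$.

\begin{lemma}\label{regular}
{\rm (a)} $\|A_{j-1}\cdots A_i\|\le CS\,|v_j|/|v_i|$ for all $i\le j$.

{\rm (b)} Suppose that the $A_i$ are smooth functions on a closed manifold and
$\|A_i\|_{C^q}\le C_qn^{2q}$ for all $q$. Then the derivatives of $v_j$ of order $q$ are
bounded at each point by $C'_q(n^3S)^q|v_j|$, and the function $1/S$ is $Cn^3$-Lipschitz.
\end{lemma}

\begin{proof}
We complete each $v_i/|v_i|$ to an orthonormal basis of determinant one. In these bases $A_i$
is upper triangular with diagonal entries $(|v_{i+1}|/|v_i|)^{\pm1}$. So the diagonal entries
of $A_{j-1}\cdots A_i$ are $(|v_j|/|v_i|)^{\pm1}$, and its remaining entry is bounded by
$$
C\sum_{l=i}^{j-1}\frac{|v_j|}{|v_{l+1}|}\cdot\frac{|v_i|}{|v_l|}\,\le\,
C\,\frac{|v_j|}{|v_i|}\sum_{l=i}^{j-1}\frac{|v_i|^2}{|v_l|^2}.
$$
This gives (a). By the Leibniz rule, a derivative of $v_j$ of order $q$ is a sum of at most
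$n^q$ terms. In each term the differentiated factors contribute at most $Cn^{2q}$. Each of
these factors is followed by a product to which (a) applies, and the ratios of lengths
telescope to at most $C|v_j|$. This proves the first claim in (b). For $q=1$ it gives
$\|dS\|\le Cn^3S^2$, which is the second claim.
\end{proof}

For $M_-,M_+\in G$ we write
$$
\Delta(M_-,M_+)=\max\left\{\|M_+\|/\|M_-\|,\ \|M_-\|/\|M_+\|\right\}.
$$

\begin{lemma}\label{align}
Let $M_-$ and $M_+^{-1}$ be two products as above, with final vectors $v^-,v^+$ and sums
$S^-,S^+$. If $J\in G$, $\|J\|\le2$, and $Jv^-$ is proportional to $v^+$, then
$$
\|M_+JM_-\|\le C(S^-S^+)^2\,\Delta(M_-,M_+).
$$
\end{lemma}

\begin{proof}
Let $p=|v^-|$ and $q=|v^+|$. In the bases from the previous proof $J$ is upper triangular and
$$
M_-=\begin{pmatrix}p&O(S^-p)\\0&1/p\end{pmatrix},\qquad
M_+=\begin{pmatrix}1/q&O(S^+q)\\0&q\end{pmatrix}.
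$$
Since $1/p\le S^-p$, all entries of $M_+JM_-$ are at most $CS^-S^+\max\{p/q,q/p\}$. It remains
to use $p\le\|M_-\|\le CS^-p$ and $q\le\|M_+\|\le CS^+q$.
\end{proof}

\begin{lemma}\label{frozen}
For every compact set $\mathcal K\subset G$ and $\e>0$ there exists $\eta>0$ such that for
all sufficiently large $n$ the following holds. If $A_1,\dots,A_n\in G$ are within $\eta$ of a
matrix $A\in\mathcal K$ with spectral radius $\rho(A)$, then
$\big|\log\|A_n\cdots A_1\|-n\log\rho(A)\big|\le\e n$.
\end{lemma}

\begin{proof}
By compactness and continuity of $\rho$, it suffices to consider one matrix $A$. For the upper
bound we use an operator norm in which the norm of $A$ is close to $\rho(A)$. The lower bound
is trivial if $\rho(A)=1$. Otherwise, a narrow cone around the expanded eigenline is preserved
by all nearby matrices and is expanded by them at a rate close to $\rho(A)$.
\end{proof}

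\subsection{Expansion on average}
Let $B_1(u)=D(u)$ and $B_2(u)=D(-u)$, and let $B_3(u)$ and $B_4(u)$ be their conjugates by the
rotation through $\pi/4$.

\begin{lemma}\label{four}
For every $u\in\R$ and every unit vector $v\in\C^2$,
$$
\sum_{i=1}^4\log|B_i(u)v|\ge\log\cosh2u.
$$
\end{lemma}

\begin{proof}
For $v=(z_1,z_2)$ let $x=|z_1|^2-|z_2|^2$ and $y=2\operatorname{Re}z_1\bar z_2$, so that
$x^2+y^2\le1$. The four numbers $|B_iv|^2$ are $\cosh2u\pm x\sinh2u$ and
$\cosh2u\pm y\sinh2u$. Their product is at least $\cosh^42u-\cosh^22u\,\sinh^22u=\cosh^22u$.
\end{proof}

\subsection{Squeezing a segment}
We use the next lemma to make a cocycle trivial on a long thin strip by a change of
coordinates.

\begin{lemma}\label{squeeze}
Let $J\subset(0,1)$ be a closed interval, $s_*\in J$, and $t_0\in\T$. Let $V$ be a
neighborhood of $\{t_0\}\times J$ in $\T^2$ and let $V'$ be a neighborhood of $(t_0,s_*)$.
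There exists an area preserving diffeomorphism, supported in a disc in $V$, that maps
$\{t_0\}\times J$ into $V'$ and preserves $\{t_0\}\times[0,s_*]$ and $\{t_0\}\times[s_*,1]$.
\end{lemma}

\begin{proof}
Take the Hamiltonian $\chi(t,s)(t-t_0)(s-s_*)$, where $\chi$ is a bump function equal to $1$
on the segment. Its flow preserves the circle $t=t_0$ and is given there by
$\dot s=-\chi\cdot(s-s_*)$. We take the map of this flow for a large time.
\end{proof}

\section{Cancellation along slow orbits}\label{slow}

Let $N$ be a closed manifold of dimension $d$, and let $t:N\to\T$ and $\omega:N\to\R$ be
smooth. We consider diffeomorphisms $W=W_\beta$ of $N$ and smooth maps $A=A_\beta:N\to G$,
where the parameter $\beta>0$ runs over a set accumulating at $0$. We assume the following.

\begin{itemize}
\item[(H1)] $t\circ W=t+\beta\omega$ and $\omega\circ W=\omega$. For each $q$, the $C^q$ norms
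of $A_\beta$ are bounded, and the $C^q$ norms of $W^i$, $|i|\le5/\beta$, are $O(1/\beta)$.
\item[(H2)] There are points $t_1,\dots,t_m\in\T$, numbers $0<\gamma<\ell/10$, and smooth
functions $\zeta_j:N\to[0,1]$, all independent of $\beta$, such that the arcs $|t-t_j|<\ell$
are disjoint, $\zeta_j\circ W=\zeta_j$, $\,1/2\le\omega\le1$ on $\supp\zeta_j$, and
$$
A=I\quad\text{on}\quad\supp\zeta_j\cap\{|t-t_j|\le5\gamma\}.
$$
\end{itemize}

We set $n=\lfloor\ell/\beta\rfloor-5$. The {\em window} centered at $y\in N$ is the orbit
segment $W^{-n}y,\dots,W^{n-1}y$. For a map $A':N\to G$, the products over its two halves are
$$
M_-(y)=A'(W^{-1}y)\cdots A'(W^{-n}y),\qquad M_+(y)=A'(W^{n-1}y)\cdots A'(y).
$$

\begin{proposition}\label{cancel}
For any $r\ge1$ and $\delta>0$ there is $C$ such that for all sufficiently small $\beta$
there exists a smooth map $E:N\to G$ with the following properties.
\begin{itemize}
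\item[(a)] $\|E-I\|_{C^r}<\delta$, and $E=I$ outside
$\bigcup_j\left(\supp\zeta_j\cap\{|t-t_j|<\ell\}\right)$.
\item[(b)] Let $x\in N$. For all but at most $24d$ of the indices $j$ with $\zeta_j(x)=1$,
there is a point $y=W^ix$ with $0\le i\le(\beta\omega(x))^{-1}+3$ and $|t(y)-t_j|\le2\beta$
at which the products of $A'=AE$ satisfy
\begin{equation}\label{cancelling}
\|M_+(y)M_-(y)\|\le n^C\,\Delta(M_-(y),M_+(y)).
\end{equation}
\end{itemize}
\end{proposition}

A window satisfying \eqref{cancelling} will be called {\em cancelling}. It is important that
the number of exceptions depends only on $d$.

\begin{proof}
We make three perturbations. A weak expansion followed by a weak contraction brings the two
directions to be matched exponentially close to each other. A small random term ensures that
they depend on the point in a polynomially controlled way. A shear then makes them equal.

We fix a smooth function $\kappa:\R\to[0,1]$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on
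$[1/2,\infty)$. We set $\hat\zeta_j=\kappa(2\zeta_j)$, so that $\hat\zeta_j=1$ on the support
of $\kappa(\zeta_j)$. The constants below do not depend on $\beta$ or on the random choices.

\vskip.2cm
\noindent{\bf The first two perturbations.}
Let $\psi\not\equiv0$ be a smooth odd function supported in $\gamma\le|t|\le2\gamma$, with
$\psi(t)\ge0$ for $t<0$. Let $\chi:\R\to[0,1]$ be smooth, supported in $(0,1)$, and equal to
$1$ on $[1/4,3/4]$. We set
$$
\eta=n^{-r-1},\qquad n_0=\lceil4\gamma/\beta\rceil+3 ,
$$
and note that $n^2\le1/\eta$. We take independent random variables $\xi_j$, uniform in
$[0,1]$, and $X_{jl}$, uniform in the ball of radius $\eta$ in $\mathfrak g$. Here $l$ runs
over the integers with $n_0\le|l/2|\le n+2$. On the set where $|t-t_j|<\ell$ and $\omega>1/4$
we define
$$
\tau_j=\frac{t-t_j}{\beta\omega}-\xi_j .
$$
This function increases by $1$ under $W$, and all its derivatives are $O(n)$. On this set let
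$$
E_j=\exp\Big(\hat\zeta_j\sum_l\chi(\tau_j-l/2)\,X_{jl}\Big)\cdot
D\big(\delta_1\hat\zeta_j\,\psi(t-t_j)\big),
$$
and let $E_j=I$ elsewhere. This map is smooth, and its two factors have disjoint supports. The
first factor is $O(1/n)$ close to $I$ in $C^r$. We fix $\delta_1>0$ so small that
$E_1\cdots E_m$ is $\delta/2$ close to $I$ in $C^r$ for small $\beta$, and we set
$\tilde A=AE_1\cdots E_m$.

For $y\in N$ we apply \eqref{S} to the two sequences
$$
A_i=\tilde A(W^{i-n}y)\qquad\text{and}\qquad A_i=\tilde A(W^{n-1-i}y)^{-1},\qquad 0\le i<n.
$$
We denote their final vectors by $v^-(y)$, $v^+(y)$ and their sums by $S^-(y)$, $S^+(y)$. By
(H1), both sequences satisfy the assumption of Lemma \ref{regular}(b). We define
$$
\varrho_j=\frac{\tau_j(1-\tau_j)}{S^-S^+}\quad\text{where }\,0<\tau_j<1,\qquad
\varrho_j=0\quad\text{elsewhere}.
$$
This function is $Cn^3$-Lipschitz on a fixed neighborhood of $\supp\zeta_j$.

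Suppose that $\hat\zeta_j(y)=1$ and $0<\tau_j(y)<1$. Then the window centered at $y$ lies in
$\{|t-t_j|<\ell\}$, and each of the two sequences consists of three consecutive parts.
\begin{itemize}
\item[(1)] The first $i_0\ge1$ terms are taken at the points where $|\tau_j|\ge n_0+1$. Each of
them involves some $X_{jl}$ with coefficient $1$. This $X_{jl}$ enters no other term, since
$\chi$ is supported in $(0,1)$.
\item[(2)] The next terms, at most three in number, are close to $I$.
\item[(3)] The remaining terms have the form $D(u_i)$ with $u_i\ge0$ and $\sum u_i\ge cn$.
\end{itemize}
In (2) and (3) we used that $A=I$ for $|t-t_j|\le5\gamma$.

\vskip.2cm
\noindent{\bf A probability estimate.}
We fix $x$ with $\zeta_j(x)=1$. We take the first point of its forward orbit at which
$t-t_j\in[0,\beta\omega)$. Almost surely, either this point or the next one satisfies
$0<\tau_j<1$, and we denote the one that does by $y$. We claim that
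\begin{equation}\label{prob}
\operatorname{Prob}\{\varrho_j(y)<\eta^{-21}\}\le C\eta .
\end{equation}
The value $\tau_j(y)$ is uniformly distributed in $(0,1)$, so $\tau_j(1-\tau_j)<\eta$ with
probability at most $4\eta$. Now we fix $\xi_j$, and hence $y$, and consider either of the two
sequences.

Let $i<i_0$ and $i'>i$. We condition on all variables except the $X_{jl}$ assigned to the term
$i$ in (1). Then $v_{i'}=Pe^{X}v$, where $P\in G$ and $v$ are fixed, $|v|\ge c|v_i|$, and $X$
is uniform in a ball of radius $\eta$ at distance $O(\eta)$ from $0$. Since $\|P\|\ge1$, there
is a unit covector $\phi$ such that $|v_{i'}|\ge|\phi(e^Xv)|$. As $\mathfrak gv$ is the whole
plane, near $X=0$ the function $\operatorname{Re}\phi(e^Xv)$ has derivative at least $c|v|$ in
some fixed unit direction. Therefore
$$
\operatorname{Prob}\{|v_{i'}|<\eta^4|v_i|\}\le C\eta^3 .
$$
There are at most $n^2$ such pairs, so with probability at least $1-C\eta$ none of these
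events occurs. For $i_0\le i\le i'$ we have $|v_i|\le\max\{C|v_{i_0-1}|,|v_{i'}|\}$ by (2),
(3), and the convexity of $u\mapsto|D(u)v|^2$. Hence
$S^\pm(y)\le Cn^2\eta^{-8}\le\eta^{-10}$ with probability at least $1-C\eta$. This proves
\eqref{prob}.

\vskip.2cm
\noindent{\bf Passing to all orbits.}
For each set of indices $\mathcal J\subset\{1,\dots,m\}$ we choose an $\eta^{-24}$-dense subset
of $\bigcap_{j\in\mathcal J}\{\zeta_j=1\}$ with at most $C\eta^{-24d}$ points. For a fixed $x$,
the event in \eqref{prob} depends only on the variables with first index $j$. So these events
are independent for different $j$. The probability that more than $24d$ of them occur at one of
the chosen points is at most $C\eta^{-24d}\eta^{24d+1}<1$. We fix values of the variables for
which this does not happen.

Now let $x$ be arbitrary, let $\mathcal J=\{j:\zeta_j(x)=1\}$, and let $x'$ be a point chosen
for $\mathcal J$ within $\eta^{-24}$ of $x$. Near $x$, the functions $\varrho_j\circ W^i$ with
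$j\in\mathcal J$ and $0\le i\le5/\beta$ have Lipschitz constant at most $Cn^4\le C\eta^{-2}$.
Comparing $x$ with $x'$, we see that for all but at most $24d$ indices $j\in\mathcal J$ there is
a point $y=W^ix$ with
\begin{equation}\label{good}
\varrho_j(y)\ge\eta^{-21}/2\ \cdot\eta^{42}=\eta^{21}/2,\qquad
0\le i\le(\beta\omega(x))^{-1}+3 .
\end{equation}
Here and in \eqref{prob} the threshold is the product of the three bounds obtained above,
$\tau_j(1-\tau_j)\ge\eta$ and $1/S^\pm\ge\eta^{10}$. That is, the event in \eqref{prob} is to
be read as $1/\varrho_j(y)>\eta^{-21}$.

\vskip.2cm
\noindent{\bf The shear.}
Let $\sigma^\pm$ be the ratio of the second coordinate of $v^\pm$ to the first. We set
$$
z_j=\kappa(\zeta_j)\,\kappa(\eta^{-21}\varrho_j)\,(\sigma^+-\sigma^-),\qquad
E=E_1\cdots E_m\,U^-(z_1+\dots+z_m).
$$
On the support of the product of the two cut-off functions we have $S^\pm\le\eta^{-21}$, and
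the description (1)--(3) applies. Let $i_1$ be the index at which part (3) begins. The second
coordinate of $v_n$ is at most $e^{-cn}|v_{i_1}|\le e^{-cn}\sqrt S\,|v_n|$. Hence $\sigma^\pm$
are defined there and $|\sigma^\pm|\le e^{-cn/2}$ for small $\beta$.

By Lemma \ref{regular}(b), on this support the derivatives of $S^\pm$ and $\sigma^\pm$ of any
fixed order are bounded by a power of $n$. So $z_j$ is smooth, its $C^0$ norm is exponentially
small, and its $C^{2r}$ norm is bounded by a power of $n$. The interpolation inequality
$\|z\|_{C^r}^2\le C\|z\|_{C^0}\|z\|_{C^{2r}}$ shows that $\|z_j\|_{C^r}\to0$ as $\beta\to0$.
This proves (a).

Let $y$ satisfy \eqref{good}. Then $|t(y)-t_j|\le2\beta$, and $y$ is the only point of its
window at which the shear can be nontrivial. At this point $z_j=\sigma^+-\sigma^-$, so
$J=U^-(z_j(y))$ takes the line of $v^-(y)$ to the line of $v^+(y)$. Lemma \ref{align} now gives
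\eqref{cancelling}.
\end{proof}

\section{Proof of Theorem \ref{main cocycle}}

In this section $G=SL(2,\C)$ and $M=\T^2\times G/\Gamma$, where $\Gamma$ is a cocompact
lattice. We use coordinates $(\theta,s)$ on $\T^2$ and set
$R_\alpha(\theta,s)=(\theta+\alpha,s)$. We denote by $\mathcal H$ the group of area preserving
diffeomorphisms of $\T^2$ equal to the identity near $\{s=0\}$, and by $\mathcal B$ the group
of smooth maps $\T^2\to G$ equal to $I$ near $\{s=0\}$. A pair $(T,A)$ denotes the map
$(y,g\Gamma)\mapsto(Ty,A(y)g\Gamma)$ of $M$. It preserves the volume if $T$ preserves the area.

The theorem will be obtained by applying the next proposition to one periodic orbit at a time.

\begin{proposition}\label{finite}
Let $A\in\mathcal B$, let $q_0$ be a positive integer, and let $\alpha\in q_0^{-1}\Z$. Then
every $C^\infty$ neighborhood of $(R_\alpha,A)$ contains a map $(hR_{\alpha'}h^{-1},A')$ of
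finite order, where $\alpha'\in\Q$, $A'\in\mathcal B$, and $h\in\mathcal H$ commutes with
$R_{1/q_0}$.
\end{proposition}

We first prove a factorization lemma. It is the reason for working with complex matrices.

\begin{lemma}\label{factor}
There exist an integer $m_0$ and numbers $e_r$ with the following property. Let $\Pi$ be a
finite union of rectangles, $r\ge1$, and let $R$ be sufficiently large. If $P:\Pi\to SL(2,\C)$
is smooth and $\|P\|_{C^r}\le R$, then
$$
P=U_1(z_1)\cdots U_{m_0}(z_{m_0}),\qquad U_i\in\{U^+,U^-\},\qquad\|z_i\|_{C^r}\le R^{e_r},
$$
where the $z_i$ are smooth and $z_i(y)$ depends only on $P(y)$. Moreover, at each point where
$P=I$ we have $U_1(\zeta z_1)\cdots U_{m_0}(\zeta z_{m_0})=I$ for all $\zeta\in\R$.
\end{lemma}

\begin{proof}
All maps below have $C^r$ norms bounded by powers of $R$ that depend only on $r$. We write
$P=kD(u)U^+(z)$ with $k\in SU(2)$ and $u\in\R$. We have
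$$
D(u)=U^+(e^u)\,U^-(-e^{-u})\,U^+(e^u-1)\,U^-(1)\,U^+(-1).
$$
The image of $k$ is covered by $R^C\rho^{-2}$ balls of radius $\rho$, while $SU(2)$ has
dimension three. So the image misses a ball of radius $R^{-C'}$ centered at some point $-k_0$.
Then $k=k_0e^X=e^{X_0}e^X$, where $X_0$ is constant, $X$ is smooth, and both are bounded by an
absolute constant. Hence $k$ is a product of a fixed number of factors within $1/10$ of $I$. If
$g$ is such a factor, then the upper right entry of $gU^+(1)$ has modulus at least $1/2$, and we
factor $gU^+(1)$ by the identity
$$
\begin{pmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{pmatrix}
=U^-\Big(\frac{g_{22}-1}{g_{12}}\Big)\,U^+(g_{12})\,U^-\Big(\frac{g_{11}-1}{g_{12}}\Big).
$$
This gives a factorization whose coefficients depend only on $P(y)$. On the set $\{P=I\}$ it is
a word with constant coefficients and with value $I$. Appending the formal inverse of this word
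gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
We fix $r\ge1$ and construct a $C^r$ small perturbation. Adding $1/(q_0^2l)$ to $\alpha$, with
$l$ large, we may assume that $\alpha=p/q$ in lowest terms and that $q_0$ divides $q$. Let
$t=q\theta\in\T$. A diffeomorphism of the $(t,s)$ torus given by Lemma \ref{squeeze} and
supported away from $\{s=0\}$ lifts to an element of $\mathcal H$ that commutes with $R_{1/q}$.
We will make two changes of coordinates of this kind, and $h$ will be their composition. In the
final coordinates the new base map will be
$$
W=R_{\alpha+\beta/q},\qquad\text{where }\ \beta=1/L\ \text{ and }\ Lp\equiv-1\pmod q .
$$
Then $W^L$ is the identity and $t\circ W=t+\beta$, so $t$ goes once around $\T$ in each period.
The integer $L$ will be chosen last. Our goal is to make the product of the matrices over a
period, which we call the monodromy, equal to $I$ everywhere.

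\vskip.2cm
\noindent{\bf Reserving two strips.}
We apply Lemma \ref{squeeze} at two values of $t$, with $s_*$ close to $0$ and to $1$
respectively. In the new coordinates there are disjoint closed arcs $I_1,I_2$ with rational
endpoints and $0<\sigma<1/100$ such that $A=I$ on the sets
$$
\{|s|\le3\sigma\},\qquad I_1\times[0,2/3+3\sigma],\qquad I_2\times[1/3-3\sigma,1],
$$
written in terms of $(t,s)$. Let $\Pi_1=I_1\times[0,2/3]$ and $\Pi_2=I_2\times[1/3,1]$. We fix
smooth functions $\phi_1(s)$ and $\phi_2(s)$ supported in $(0,2/3)$ and in $(1/3,1)$, and equal
to $1$ on $[\sigma,1/2]$ and on $[1/2,1-\sigma]$ respectively.

We claim that there is $c_0>0$ such that the following holds for large $L$. Let
$z_1,\dots,z_{m_0}$ be smooth functions on $\Pi_\iota$, $\iota=1$ or $2$, that are constant
along each passage of an orbit through $\Pi_\iota$ and satisfy $\|z_i\|_{C^r}\le e^{c_0L}$. Then
there is a perturbation of the cocycle, of the allowed size and supported in the interior of
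$\Pi_\iota$, after which the product along each passage equals
\begin{equation}\label{insert}
U_1(\phi_\iota z_1)\cdots U_{m_0}(\phi_\iota z_{m_0}).
\end{equation}

We divide $I_\iota$ into $m_0$ equal arcs and realize one factor on each. Consider a factor
$U^-(\phi_\iota z)$. Let $\psi\ge0$ be a nonzero bump function in the first third of the arc.
Let $\psi'$ be its translate by an integer multiple of $\beta$, supported in the last third. Let
$\hat\phi(s)$ be a bump function in the same interval as $\phi_\iota$ and equal to $1$ on
$\supp\phi_\iota$. On the first and last thirds we use the cocycle
$D(\delta_0\hat\phi\cdot(\psi-\psi'))$, where $\delta_0>0$ is fixed and small enough for this to
be of the allowed size. The sums of $\delta_0\psi$ and of $\delta_0\psi'$ along a passage have
the same value $u$. We have $u\ge cL$, and the derivatives of $u$ are $O(L)$. Near the midpoint
$t_*$ of the arc we use the cocycle
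$$
U^-\big(\chi_0((t-t_*)/\beta)\,e^{-2u}\phi_\iota z\big),
$$
where $\chi_0$ is a bump function whose integer translates sum to $1$. The product along a
passage is $U^-(\phi_\iota z)$, because $D(-u)U^-(w)D(u)=U^-(e^{2u}w)$. The middle term is
$CL^re^{-2cL}\|z\|_{C^r}$ close to $I$ in $C^r$. For a factor $U^+$ we reverse the sign of
$\delta_0$ in the diagonal terms. This proves the claim with $c_0=c$.

\vskip.2cm
\noindent{\bf Making the monodromy small.}
Let $\e>0$; it will be chosen small compared with $c_0$. We divide $\T$ into $m>1/\e$ equal arcs
$T_j$ with centers $t_j$ and half-length $\ell$, so that $I_1$ and $I_2$ are unions of these
arcs. Let $J_j$ be $[2/3,1]$ if $T_j\subset I_1$, $\,[0,1/3]$ if $T_j\subset I_2$, and $[0,1]$
otherwise. Let $J_j^{i}$ be $J_j$ shortened by $i\sigma$ at each end. Then $A=I$ for $t\in T_j$
and $s\notin J_j^3$.

We apply Lemma \ref{squeeze} to each segment $\{t_j\}\times J^2_j$, with $s_*$ an endpoint of
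$J_j^2$ and with support in $\{|t-t_j|<\e\ell\}\times J_j^1$. In the new coordinates (H1) and
(H2) hold with $\omega=1$, some $\gamma>0$, and functions $\zeta_j(s)$ supported in $J^2_j$ and
equal to $1$ on $J_j^3$. We apply Proposition \ref{cancel} with a sufficiently small $\delta<\e$
and denote the resulting cocycle by $A_1$. Neither this change of coordinates nor this
perturbation affects $\Pi_1$, $\Pi_2$, or $\{|s|\le\sigma\}$.

We claim that if $m$ is large, $\delta$ is small, and then $L$ is large, the product of $A_1$
along every orbit segment of length at most $L$ has norm at most
\begin{equation}\label{small}
e^{C_1\e L},\qquad\text{where $C_1$ does not depend on $\e$.}
\end{equation}
We fix an orbit. It spends $L/m+O(1)$ steps over each arc $T_j$, and there are three cases.

If $s\notin J_j^3$, then the matrices over $T_j$ are $\delta$ close to $I$, except for
$\e L/m+O(1)$ of them. So their product has norm at most $e^{C\e L/m}$.

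Suppose that the passage over $T_j$ is, up to $O(1)$ steps, a cancelling window with center $y$.
We discard the steps with $|t-t_j|<\e\ell$ and group the others into blocks of $q$ steps that
start at times divisible by $q$, counted from $y$. If $m$ is large and $\delta$ is small, the
product over each block is as close as we wish to the single matrix
$A(R_\alpha^{q-1}y)\cdots A(y)$, where $A$ is the cocycle before the second change of
coordinates. By Lemma \ref{frozen}, $\log\|M_-(y)\|$ and $\log\|M_+(y)\|$ then differ by at most
$C\e L/m$. By \eqref{cancelling}, the product over $T_j$ again has norm at most $e^{C\e L/m}$.

By Proposition \ref{cancel} with $d=2$, at most $48$ arcs belong to neither case. In addition, a
segment crosses at most two arcs only partially. Each of these arcs contributes at most
$e^{CL/m}\le e^{C\e L}$. This proves \eqref{small}.

Since $W$ is an isometry and $A_1$ is bounded in $C^r$ as $L\to\infty$, the Leibniz rule and
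\eqref{small} show that these products have $C^r$ norms at most $R=e^{(r+2)C_1\e L}$ for large
$L$.

\vskip.2cm
\noindent{\bf Removing the monodromy.}
Let $P(y)$ be the monodromy of $A_1$ starting at $y\in\Pi_1$. It is constant along passages
through $\Pi_1$, since $A_1=I$ there. We factor $P^{-1}$ by Lemma \ref{factor} and insert the
product \eqref{insert} in $\Pi_1$. The monodromy becomes $I$ for $\sigma\le s\le1/2$. It remains
$I$ for $|s|\le\sigma$, by the last assertion of the lemma.

Let $P'$ be the new monodromy starting in $\Pi_2$. Locally it is a product of \eqref{insert} and
two products of $A_1$, so its $C^r$ norm is bounded by a power of $R$ that depends only on $r$.
We factor $(P')^{-1}$ and insert \eqref{insert} in $\Pi_2$. At the points where $\phi_2\ne1$ we
have $P'=I$. So the monodromy becomes $I$ everywhere.

In both insertions the $C^r$ norms of the coefficients are bounded by a power of $R$ that
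depends only on $r$. They are less than $e^{c_0L}$ if $\e$ was chosen small enough. The resulting
cocycle belongs to $\mathcal B$, and the $L$-th power of the resulting map is the identity.
Finally, $hWh^{-1}\to R_\alpha$ as $L\to\infty$, since $h$ was fixed before $L$.
\end{proof}

\vskip.2cm
\noindent{\bf Construction of the cocycle.}
Let $X=\{1,2,3,4\}^\Z$. We call a cocycle {\em admissible} if
$$
\A_x=(hR_{\alpha(x)}h^{-1},A_x),\qquad h\in\mathcal H,\quad\alpha(x)\in\Q,\quad A_x\in\mathcal B,
$$
where $h$ is fixed, and $\alpha(x)$ and $A_x$ depend on finitely many coordinates $x_i$, all
with $i\le0$. We fix a smooth function $u\not\equiv0$ on $\T$ that vanishes near $0$, and we
start with the admissible cocycle $(\mathrm{Id},B_{x_0}(u(s)))$.

We enumerate the periodic orbits. Suppose that an admissible cocycle has return maps of finite
order on the first $l-1$ of them. Let $p$ be a point of the next orbit and let $k$ be its least
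period. Let $q_0$ be a common denominator of the values of $\alpha$. We apply Proposition
\ref{finite}, in the coordinates given by $h$, to $g=\A^k_p$ and obtain a nearby map $g'$ of
finite order. A periodic point is determined by its coordinates with $i\le0$. So there is a
cylinder $V$ in these coordinates that contains $p$ and no other point of the first $l$ orbits.
For $x\in V$ we replace $\A_x$ by $\A_x\circ g^{-1}\circ g'$.

The return map at $p$ becomes $g'$, and the earlier return maps do not change. The new cocycle is
admissible, since the new conjugacy commutes with all $R_{\alpha(x)}$. The cylinder does not
depend on $g'$, so we can make the change in $\A_x^{\pm1}$ smaller than $2^{-l}$ in the Lipschitz
norm with values in $C^l$. The cocycles then converge to a Lipschitz cocycle $\A_x=(T_x,A_x)$
that satisfies (i). It depends only on the coordinates $x_i$ with $i\le0$. Taking the
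perturbations small enough, we also ensure that for all $x$, all $y=(\theta,s)$, and all unit
vectors $v$,
$$
\log|A_x(y)v|\ge\log|B_{x_0}(u(s))v|-\Phi_0/2,\quad\text{where}\quad
\Phi_0=\frac14\int_\T\log\cosh2u(s)\,ds>0 .
$$

\vskip.2cm
\noindent{\bf Positivity of the exponent.}
We choose $(x,y)$ at random according to the product of $\mu$ and the area, and we fix a unit
vector $v_0$. Let $y_0=y$, $y_{i+1}=T_{f^ix}y_i$, and $v_{i+1}=A_{f^ix}(y_i)v_i$. The symbol $x_i$
is independent of $(y_i,v_i)$, and $y_i$ is uniformly distributed. By Lemma \ref{four}, the
expectation of $\log(|v_{i+1}|/|v_i|)$ is at least $\Phi_0/2$. So the matrix cocycle has a
positive integrated exponent. In a frame of right-invariant vector fields, the derivative of the
action of $A\in G$ on $G/\Gamma$ is $\operatorname{Ad}A$, whose norm is at least $c\|A\|^2$.
Hence $\la(\A,\mu)\ge\Phi_0>0$ for the normalized volume. This completes the proof of Theorem
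\ref{main cocycle}.

\section{Proof of Theorem \ref{main group}}

In this section $G=SL(2,\R)$ and $F$ is the free group on $a$ and $b$. We cannot use commuting
rotations as the auxiliary maps, since commutators would then have no slow orbits. We first
construct a cocycle in which every nontrivial element has a nonzero drift at every point. This
drift is an analogue of the Margulis invariant of an affine transformation.

\subsection{A cocycle with nonzero drifts}
Let $K=SU(2)$ and let $\mathfrak k\cong\R^3$ be its Lie algebra.

\begin{lemma}\label{drift}
There exist an injective homomorphism $g\mapsto\bar g$ from $F$ to $K$, with $\bar a$ and $\bar b$
arbitrarily close to $I$, and smooth maps $c_g:K\to\mathfrak k$ satisfying
$c_{gg'}(k)=c_g(\bar g'k)+c_{g'}(k)$, with the following property. For each $w\ne1$ there are
smooth maps $u,v:K\to\mathfrak k$ such that
$$
c_w(k)=v(k)+u(\bar wk)-u(k),\qquad v(\bar wk)=v(k)\ne0\qquad\text{for all }k\in K,
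$$
and $v(\bar gk)\ne v(k)$ for all $k$ whenever $g$ does not commute with $w$.
\end{lemma}

\begin{proof}
For $w\ne1$ the trace of $w$ is a real analytic function on $\operatorname{Hom}(F,K)=K\times K$.
It is not constant, because $K$ contains a free group of rank two. So its differential vanishes
only on a null subset of the tangent bundle. Hence there is a smooth curve of homomorphisms
$\rho_\tau$, with $\rho_0$ as close to the trivial one as we wish, along which all these traces
have nonzero derivative at $\tau=0$. We set
$$
\bar g=\rho_0(g),\qquad X_g=\bar g^{-1}\,\tfrac{d}{d\tau}\big|_{\tau=0}\,\rho_\tau(g),\qquad
c_g(k)=k^{-1}X_gk .
$$
The cocycle identity is the product rule. For $w\ne1$ we have $\tr(\bar wX_w)\ne0$, and so
$\bar w\ne\pm I$. Thus $\operatorname{Ad}\bar w$ is a nontrivial rotation, and we can write
$X_w=X+\bar w^{-1}X'\bar w-X'$ with $X$ on its axis. Then $\tr(\bar wX)=\tr(\bar wX_w)$, so
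$X\ne0$. We take $v(k)=k^{-1}Xk$ and $u(k)=k^{-1}X'k$. If $v(\bar gk)=v(k)$, then $\bar g$
commutes with $X$ and hence with $\bar w$. By injectivity, $g$ commutes with $w$.
\end{proof}

\subsection{A space of actions}
Let $Y=\T^4\times\T$, with coordinates $(\theta,s)$, and let $N=K\times Y$, so that $\dim N=8$. A
linear map $\Theta:\mathfrak k\to\R^4$ defines the action
$R_\Theta^X(\theta,s)=(\theta+\Theta X,s)$ of the additive group $\mathfrak k$ on $Y$. Let
$\mathcal P_0$ be the set of triples $(\varphi,B_a,B_b)$ such that
\begin{itemize}
\item $\varphi=hR_\Theta h^{-1}$ for some $\Theta$ and some volume preserving diffeomorphism $h$ of
$Y$ equal to the identity near $\{s=0\}$;
\item $B_a,B_b:N\to G$ are smooth and equal to $I$ near $\{s=0\}$.
\end{itemize}
We identify an action with its three generating vector fields. Let $\mathcal P$ be the $C^\infty$
closure of $\mathcal P_0$. It is a completely metrizable space.

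Each point of $\mathcal P$ defines a volume preserving action of $F$ on $N$ by
$$
g(k,y)=(\bar gk,\varphi^{c_g(k)}y).
$$
The maps $B_a$ and $B_b$ extend uniquely to maps $B_g:N\to G$ with
$B_{gg'}(z)=B_g(g'z)B_{g'}(z)$.

\begin{proposition}\label{generic}
For a residual set of points in $\mathcal P$,
$$
\lim_{n\to\infty}\frac1n\log\max_{|X|\le n}\|D\varphi^X\|_{C^0}=0\quad\text{and}\quad
\lim_{n\to\infty}\frac1n\log\|B_{g^n}\|_{C^0}=0\ \text{ for all }g\in F.
$$
\end{proposition}

\begin{proof}
By subadditivity, the first limit is an infimum of continuous functions on $\mathcal P$. It
vanishes on $\mathcal P_0$ and hence on a residual set.

For the second limit it suffices to consider a cyclically reduced word $w=x_l\cdots x_1$ that is
not a proper power and has $x_1\in\{a,b\}$. Indeed, every nontrivial element is conjugate to a
positive or negative power of such a word. Let $u$ and $v$ be given by Lemma \ref{drift}. The
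centralizer of $w$ is generated by $w$, so the words $g_i=x_i\cdots x_1$, $1\le i<l$, do not
commute with $w$. Hence $v(K)$ is covered by finitely many small closed balls $Q$, each contained
in an open ball $Q'$ such that
\begin{equation}\label{separate}
v(k)\in Q'\quad\Longrightarrow\quad v(\bar g_ik)\notin Q'\ \text{ for }1\le i<l,
\end{equation}
and such that some linear functional $\varpi$ on $\mathfrak k$ satisfies $1/2\le\varpi\le1$ on
$Q'$. The set $N_Q=v^{-1}(Q)\times Y$ is $w$-invariant for every point of $\mathcal P$. The
function
$$
\La=\lim_{n\to\infty}\frac1n\log\max_{z\in N_Q}\|B_{w^n}(z)\|
$$
is upper semicontinuous on $\mathcal P$, so its continuity points form a residual set. Following
the scheme of \cite{B}, we show that it vanishes at these points.

Suppose that $\La=\La_0>0$ at a continuity point. We set $m=24\cdot8+1$ and $\ell=1/(2m)$, and we
take $0<\e<\La_0/2$ such that
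\begin{equation}\label{eps}
(1-\ell/6)(\La_0+\e)<\La_0-\e .
\end{equation}
There are a neighborhood $\mathcal U$ of this point and a constant $C_0$ such that on $\mathcal U$
\begin{equation}\label{U}
\La>\La_0-\e\qquad\text{and}\qquad\max_{N_Q}\|B_{w^i}\|\le C_0e^{(\La_0+\e)i}\ \text{ for all }i\ge0 .
\end{equation}
For the second inequality we choose one $i$ with $\max_{N_Q}\|B_{w^i}\|<e^{(\La_0+\e)i}$, which is
an open condition, and use submultiplicativity. We will find a point of $\mathcal U$ that violates
the first inequality.

\vskip.2cm
\noindent{\bf Creating slow orbits.}
We take a point of $\mathcal U\cap\mathcal P_0$ for which the image of $\Theta$ lies in a rational
hyperplane, and we work in the coordinates given by $h$. After an automorphism of $\T^4$ we can
write $\theta=(\theta',t)$, where $t\in\T$ is preserved by $R_\Theta$. There is a small $s_0>0$
such that $B_a=B_b=I$ for $|s|\le s_0$.

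Let $t_1,\dots,t_m$ be equally spaced and let $J=[s_0/2,1-s_0/2]$. We apply Lemma \ref{squeeze} to
the segments $\{t_j\}\times J$, with $s_*=s_0/2$ and with supports in
$\{|t-t_j|<\e'\ell\}\times(0,1)$, where $\e'>0$ is small. The resulting diffeomorphism of $Y$ acts
only on $(t,s)$, so it commutes with $R_\Theta$, and we absorb it into $h$. Now for some
$0<\gamma<\ell/10$ we have $B_a=B_b=I$ when $|t-t_j|\le6\gamma$ and $s\in J$.

We replace $\Theta$ by the map $\Theta_\beta$ with the same $\theta'$-component and with
$t$-component $\beta\varpi$. In the coordinates $(k,\theta-\Theta_\beta u(k),s)$ the element $w$
acts by
$$
W(k,\theta,s)=(\bar wk,\ \theta+\Theta_\beta v(k),\ s).
$$
These changes of coordinates and their inverses are bounded in every $C^q$, and they move $t$ by
$O(\beta)$. Each letter of $w$ preserves $s$ and also moves $t$ by $O(\beta)$. Since
$v(\bar wk)=v(k)$, the derivatives of $W^i$ of each order grow at most linearly in $|i|$. So for
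small $\beta$ the assumptions (H1) and (H2) hold with $A=B_w$, $\,\omega=\varpi\circ v$, and
$\zeta_j=\zeta(v(k),s)$. Here $\zeta$ is a smooth function supported in $Q'\times J$ and equal to
$1$ on $Q\times[s_0,1-s_0]$.

\vskip.2cm
\noindent{\bf Lowering the growth rate.}
Let $E$ be given by Proposition \ref{cancel}. We replace $B_{x_1}$ by $B_{x_1}E$. If $r$ is large
and $\delta$ and $\beta$ are small, the new point lies in $\mathcal U\cap\mathcal P_0$. In the
product $B_w(z)$, the map $B_{x_1}$ is evaluated at $z$ in the first factor. Since $w$ is
cyclically reduced, every other occurrence of $B_{x_1}$ or of its inverse is evaluated at a point
$g_iz$ with $1\le i<l$. By \eqref{separate}, on $N_Q$ the new $B_w$ is therefore exactly $AE$.

Let $L=\lceil5/\beta\rceil$ and let $x\in N_Q$ have $|s|\ge s_0$. We apply Proposition
\ref{cancel}(b) to $W^nx$. Since $m>24\dim N$, the first $L$ points of the orbit of $x$ contain a
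cancelling window. By \eqref{cancelling} and \eqref{U}, the product over its $2n$ points has norm
at most $n^CC_0e^{(\La_0+\e)n}$. Using \eqref{U} for the two remaining pieces, we obtain
$$
\|B_{w^L}(x)\|\le n^CC_0^3\,e^{(\La_0+\e)(L-n)}\le e^{(1-\ell/6)(\La_0+\e)L}
$$
for small $\beta$, because $n/L\to\ell/5$.

If $x\in N_Q$ has $|s|\le s_0$, then the matrices along its orbit are $\delta$ close to $I$ except
when $|t-t_j|<2\e'\ell$ for some $j$. Hence $\|B_{w^L}(x)\|\le e^{C(\delta+\e')L}$, where $C$
depends only on the bound in \eqref{U}. This is less than $e^{\La_0L/2}$ if $\e'$ and $\delta$ were
chosen small. By \eqref{eps}, the new point has $\La<\La_0-\e$, which contradicts \eqref{U}.
\end{proof}

\subsection{Positivity of the random exponents}
The function
$$
\Phi=\int_N\ \min_{|\xi|=1}\ \sum_{g\in\{a^{\pm1},b^{\pm1}\}}\log|B_g(z)\xi|\ dz
$$
is continuous on $\mathcal P$. Let $\varphi$ be trivial, $B_a=B_1(u_0(s))$, and $B_b=B_3(u_0(s))$,
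where $u_0\not\equiv0$ is smooth and vanishes near $0$. Then $B_{a^{-1}}=B_2(u_0(s))$ and
$B_{b^{-1}}=B_4(u_0(s))$, so $\Phi>0$ by Lemma \ref{four}. We may take $u_0$ arbitrarily small.
Hence, arbitrarily close to the trivial triple, there is a point of $\mathcal P$ that has $\Phi>0$
and satisfies Proposition \ref{generic}. We fix such a point.

We use F.~Ledrappier's form of Furstenberg's theorem \cite{L}. Consider independent random
compositions, with a finitely supported law $\nu$, of continuous $G$-valued skew products over
maps that preserve a probability measure on $N$. If the integrated top exponent is zero, then every
$\nu$-stationary measure on $N\times\R P^1$ that projects to the given measure is invariant under
all maps in $\supp\nu$.

Suppose that $\supp\nu$ generates $F$ and that the integrated exponent of $B$ for $\nu$ and the
volume is zero. A stationary measure $\hat m$ that projects to the normalized volume exists by
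compactness, and by this theorem it is $F$-invariant. The cocycle identity then shows that the
integrals of $\log|B_g(z)\xi|$ and $\log|B_{g^{-1}}(z)\xi|$ against $\hat m$ have sum zero. Adding
these equalities for $g=a$ and $g=b$, we get $0\ge\Phi$, a contradiction. So this exponent is
positive.

\subsection{The action on $M$}
Let $P=PSL(2,\R)/\Gamma$ be the unit tangent bundle of a closed orientable hyperbolic surface
$\Sigma_0$. The group $F$ acts on $N\times P$ by $g(z,p)=(gz,B_g(z)p)$. The action preserves the
volume, and it is faithful since it is faithful on $K$. The derivative of $g$ is block triangular.
Its diagonal blocks are an isometry, $D\varphi^{c_g(k)}$, and $\operatorname{Ad}B_g(z)$. Since
$|c_{g^n}|\le Cn$, Proposition \ref{generic} shows that the diagonal blocks of $Dg^n$ grow
uniformly subexponentially. Each off-diagonal block is a sum of $O(n^2)$ products of at most three
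such blocks and two bounded factors. So $g$ has subexponential growth. The block
$\operatorname{Ad}B_g$ gives $\la(\nu)>0$. Thus (i) and (ii) hold on the $11$-dimensional manifold
$N\times P$.

It remains to move this action to $M$. Let $\Sigma=K\times\T^4\times P\times\T^{\dim M-11}$. We
check that $\Sigma$ embeds as a hypersurface in Euclidean space. If $\Sigma'$ is a closed
hypersurface in a half-space of $\R^d$, then spinning it gives a hypersurface $\Sigma'\times S^j$
in $\R^{d+j}$. In particular, $\Sigma_0\times S^2$ is a hypersurface in $\R^5$. It contains $P$ as
a two-sided hypersurface. So $P$ has trivial normal bundle in $\R^5$, and the boundary $P\times\T$
of its tubular neighborhood is a hypersurface. Further spinning gives $\Sigma$. Thus
$\Sigma\times[-1,2]$ embeds in a ball in $M$. After reparametrizing the normal segments, the volume
of $M$ is a constant multiple of the product volume there.

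We let $F$ act trivially on the additional torus factor and cut along $\{s=0\}$. This gives an
action on $\Sigma\times[0,1]$. By the definition of $\mathcal P$, there is a linear map $\Theta$
such that along the boundary each generator $g\in\{a,b\}$ agrees to infinite order with the map
$(k,\theta)\mapsto(\bar gk,\theta+\Theta c_g(k))$ that fixes the other coordinates. For
$s\in[-1,0]\cup[1,2]$ we let $g$ act by
$$
(k,\theta)\mapsto\big(\exp(\chi(s)\log\bar g)\,k,\ \theta+\chi(s)\,\Theta c_g(k)\big),
$$
fixing the other coordinates. Here $\chi$ is a fixed smooth function equal to $1$ near $[0,1]$ and
to $0$ near $-1$ and $2$. On the rest of $M$ we let $g$ be the identity.

The extended generators are smooth and volume preserving. On the added collars their derivatives
are block triangular with isometric diagonal blocks, so every element of $F$ has polynomial growth
there. Hence (i) and (ii) hold on $M$. The generators are as close to the identity as we wish if we
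first choose $\bar a$ and $\bar b$ close to $I$, and then choose the point of $\mathcal P$ close to
the trivial one. This completes the proof of Theorem \ref{main group}.

\end{document}
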